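# The rainbow Erdős matching conjecture for $n\ge(1+o(1))(k+1)s$, uniformly in $k$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Families $\mathcal F_1,\dots,\mathcal F_s$ are *cross-dependent* if there are no pairwise disjoint sets $F_1\in\mathcal F_1,\dots,F_s\in\mathcal F_s$. We ask for which $n$ all cross-dependent families $\mathcal F_i\subset\binom{[n]}k$ satisfy
$$\min_i|\mathcal F_i|\le \binom nk-\binom{n-s+1}k. \tag{1}$$
Equality holds when every $\mathcal F_i$ is the family $\mathcal A$ of $k$-sets meeting $[s-1]$. The rainbow Erdős matching conjecture of Aharoni–Howard and Huang–Loh–Sudakov [HLS] predicts (1) whenever $n\ge sk$ and the right side is at least $\binom{sk-1}k$.

**Previous results.** For general $k$, inequality (1) was known in the following ranges.

| Authors | Range of $n$ | Range of $s$ |
|---|---|---|
| Huang, Loh, Sudakov [HLS] | $n>3k^2s$ | all |
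| Frankl, Kupavskii [FK1] | $n\ge12sk\log(e^2s)$ | all |
| Keevash, Lifshitz, Long, Minzer [KLLM] | $n>Csk$, $C$ unspecified | all |
| Kupavskii [K], with [FK1] | $n>200sk$ | all |
| Kupavskii [K] | $n>3esk$ | $s>10^7$ |
| Lu, Wang, Yu [LWY] | $n>2sk$ | $s\ge s_0(k)$ |

The case $\mathcal F_1=\dots=\mathcal F_s$ is the classical Erdős matching conjecture. There, Frankl [F2] proved (1) for $n\ge(2s-1)k-s+1$. Frankl and Kupavskii [FK2] proved it for $n\ge\frac{5k-2}3(s-1)$ and $s$ larger than an absolute constant. For fixed $k$ and $s\ge s_0(k)$, Cao, Liu and Zhang [CLZ] reached $n\ge(k+1)(s-1)$, and Chi, Sun and Wang [CSW] then proved the conjecture for all $n$. (A proof of the whole classical conjecture is claimed in [M]. The later papers [CLZ, CSW] treat it as open, and we do not use that claim.)

**New results.**

**Theorem 1.** *For all $s\ge2$ and $k\ge1$, inequality (1) holds when $n\ge(2s+3)(k+1)-1$.*

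*More generally, let $\mathcal F_i\subset\binom{[n]}{k_i}$, $i\in[s]$, be cross-dependent, and let $k=\max k_i$. If $n+1\ge\sum_i(k_i+1)+(s+3)(k+1)$, then $|\mathcal F_i|\le\binom n{k_i}-\binom{n-s+1}{k_i}$ for some $i$.*

**Theorem 2.** *There is an absolute constant $C$ such that, for all $s\ge2$ and $k\ge1$, inequality (1) holds when*
$$n\ge(k+1)\,(s+Cs^{6/7}).$$

Theorem 1 lowers the leading constant valid for all $s,k$ from $200$ to $2$. Theorem 2 gives the range $n\ge(1+\varepsilon)(k+1)s$ for $s\ge s_0(\varepsilon)$, with $s_0$ independent of $k$. Among bounds uniform in $k$, this replaces $3e$ by $1+o(1)$ in the rainbow problem, and $5/3$ by $1+o(1)$ in the classical problem.

For $k\ge2$, complete families violate (1) at $n=sk-1$. So the threshold for (1) is $(1+o(1))sk$ whenever $s,k\to\infty$, at any relative rate. We do not settle the conjecture in the remaining window.

**Method.** Section 2 assigns a cost to each family and shows that the costs of cross-dependent families sum to at least $1$. This is self-contained and gives Theorem 1. Sections 3–5 prove Theorem 2 by combining the cost inequality with the junta truncation of [FK1] and a theorem of Vlassis and Thomas.

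Throughout, $x_+=\max(x,0)$.

## 2. A cost inequality

### 2.1 Definition of the cost

Write $B_j(z)=\binom zj$ for real $z$. For $z>j-1$ this function is positive, nondecreasing, convex and log-concave. Convexity and Pascal's rule give
$$B_{j-1}(z-1)\le B_j'(z)\le B_{j-1}(z)\qquad(z\ge j\ge1). \tag{2}$$

For $\pi,x\in[0,1]$ put
$$Q_\pi(x)=2x-x^2-\pi(1-x),\qquad g_\pi(x)=Q_\pi(x)+(\sqrt\pi-x)_+^2 .$$
Then $g_\pi(0)=0$, $g_\pi(1)=1$ and $g_\pi'(x)=2+\pi-2\max(x,\sqrt\pi)$. So $g_\pi$ is concave, nondecreasing, and linear on $[0,\sqrt\pi]$. Its derivative is $2$-Lipschitz, with $g'_\pi(1)=\pi$ and $g'_\pi(x)\le2-x$. Also, $g_\pi(x)$ is nonincreasing in $\pi$, and
$$x^2g_\pi'(x)-\pi=(1-x)\bigl(2x^2-\pi(1+x)\bigr)\ge0\qquad(\sqrt\pi\le x\le1). \tag{3}$$

Fix a real $T\ge2$. For integers $j\ge0$ and $n$ with $n+1\ge(T+1)(j+1)$, put $N=n+1-T$ and
$$\pi_{n,j}=\frac{TB_j'(N)}{B_j(N)}=\sum_{i=0}^{j-1}\frac T{N-i}\in\Bigl[\frac{Tj}N,\,1\Bigr].$$
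Define
$$f_{n,j}(y)=\begin{cases}B_j(N)\,g_{\pi_{n,j}}(Ty),&0\le y\le1/T,\\ B_j(n+1-1/y),&y\ge1/T.\end{cases}$$
This function is $C^1$ and nondecreasing, with $f_{n,j}(0)=0$ and $f_{n,j}(1)=\binom nj$. It is also concave. Indeed, $f_{n,j}'(1/t)=t^2B_j'(n+1-t)$ is nondecreasing in $t\in(0,T]$, because $B_j''\le (B_j')^2/B_j\le B_j'/T$ on $[N,\infty)$.

The **cost** of a $j$-uniform family $\mathcal F$ on $n$ points is the largest $y\in[0,1]$ such that
$$f_{n,j}(y)\le\binom nj-|\mathcal F|.$$

**Theorem 3.** *Let $\mathcal F_i\subset\binom{[n]}{k_i}$, $i\in[s]$, be cross-dependent, where $s\ge1$ and $0\le k_i\le k$. If*
$$n+1\ge\sum_i(k_i+1)+(T+3)(k+1), \tag{4}$$
*then the costs of the families sum to at least $1$.*

**Proof of Theorem 1.** Apply Theorem 3 with $T=s$. Some $\mathcal F_i$ has cost at least $1/s$, so it misses at least $f_{n,k_i}(1/s)=\binom{n-s+1}{k_i}$ sets. ∎

The proof of Theorem 3 is motivated by bidding games [LLPSU], which have also been used in fair division [BEF]. Think of the cost as a budget, and of one ground element as being auctioned at price $d$. A large price is refunded in proportion to the budgets. A small price is refunded mainly in proportion to the numbers $k_i+1$. The next lemma covers these two cases.

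### 2.2 One step

**Lemma 4.** *Let $j\ge1$ and $n\ge(T+1)(j+1)$. Put $f=f_{n,j}$, $U=f_{n-1,j}$, $V=f_{n-1,j-1}$ and $p=\frac{j+1}{n+1}$. For $\beta,d\ge0$, let $\alpha=(\beta-d)_+$ and $R=U(\beta)+V(\alpha)$.*

*(i) We have $R\ge f\bigl((\beta-pd-Td^2\beta)_+\bigr)$.*

*(ii) If $d\ge d_0$, where $0<d_0\le1$ and $d_0/(1+d_0)^2\ge p$, then $R\ge f\bigl(\beta/(1+d)\bigr)$.*

**Proof.** Write $\pi=\pi_{n,j}$, $x_0=\sqrt\pi$, $y_0=x_0/T$ and $b=B_{j-1}(N-1)=\frac jNB_j(N)$. Note that $j/N\le p\le1/T$, that $f$ is linear on $[0,y_0]$, and that $V(y)=b\,g_{\pi-T/N}(Ty)$ for $y\le1/T$.

*Preliminary estimates.* We first show that
$$f(y)\le U(y)+V(y),\qquad V'(y)\le pf'(y)\qquad(y\ge y_0). \tag{5}$$
For $y\ge1/T$, the first statement is Pascal's rule. The second follows by differentiating $B_{j-1}(z-1)=\frac jzB_j(z)$.

For $y_0\le y\le1/T$ and $x=Ty$, we have
$$f(y)=(2x-x^2)B_j(N)-T(1-x)B_j'(N).$$
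Since $g\ge Q$, both $U(y)$ and $V(y)$ are at least the analogous expressions. So Pascal's rule and its derivative give the first statement. The second follows from $V'(y)=Tb(2+\pi-T/N-2x)\le\frac jNf'(y)$. This proves (5).

Next, $g_\pi(x_0)\ge x_0$ and $T/N\le x_0^2/j$ give
$$\frac{V(y_0)}{f(y_0)}=\frac jN\Bigl(1+\frac{T(1-x_0)}{Ng_\pi(x_0)}\Bigr)\le\frac{j+x_0(1-x_0)}N\le p .$$
The last step uses $n+1\le N(1+x_0^2/j)$ and
$$\bigl(j+x_0(1-x_0)\bigr)(1+x_0^2/j)=j+x_0+x_0^3(1-x_0)/j\le j+1.$$
By concavity of $U$ and $V$, it follows that
$$R\ge\frac{\beta U(y_0)+\alpha V(y_0)}{y_0}\ge f'(0)\bigl(\beta-p(\beta-\alpha)\bigr)\qquad(\beta\le y_0). \tag{6}$$

*Proof of (i).* For $\beta\le y_0$, use (6). For $\beta\ge y_0$, we claim that
$$V'(a)\le\bigl(p+2T\beta(\beta-a)\bigr)f'(\beta)\qquad(0\le a\le\beta). \tag{7}$$
Integrating (7) gives $V(\beta)-V(\alpha)\le rf'(\beta)$, where $r=pd+Td^2\beta$. If $r\le\beta$, then (5) and concavity give $R\ge f(\beta)-rf'(\beta)\ge f(\beta-r)$. If $r>\beta$, then (i) is trivial. It remains to prove (7).

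*Case $\beta\le1/T$.* Here $V'(a)\le V'(\beta)+2T^2b(\beta-a)$. By (3) and (2), $\beta f'(\beta)\ge\pi B_j(N)\ge Tb$. Now (7) follows from (5).

*Case $a\ge1/T$.* The function $y^2f'(y)=B_j'(n+1-1/y)$ is nondecreasing on $[1/T,\infty)$. Hence, by (5),
$$\frac{V'(a)}{f'(\beta)}\le\frac{p\beta^2}{a^2}=p+\frac{p(\beta+a)(\beta-a)}{a^2}\le p+2T\beta(\beta-a).$$

*Case $a\le1/T\le\beta$.* Put $u=1-Ta\in[0,1]$ and $z=T\beta-1\ge0$. Let $S=\beta^2f'(\beta)\ge b$ and $\gamma=V'(a)/(TS)$. The bound $g'(x)\le2-x$ gives $\gamma\le1+u$. Also $V'(a)\le V'(1/T)+2Tbu$ and $V'(1/T)\le pT^2S$, so $\gamma\le Tp+2u$. Therefore
$$\frac{TV'(a)}{f'(\beta)}=(1+z)^2\gamma\le Tp+2u+z(2+z)(1+u)\le Tp+2(1+z)(u+z),$$
which is (7).

*Proof of (ii).* First suppose that $y=\beta/(1+d)\ge y_0$. This case works for every $d\ge0$. Put $h=\min(1,d/\beta)$ and $z=n+1-\min(T,1/\beta)$. For $t=1/\beta+v\le1/y$ with $v\ge0$, the definition of $f$ and (3) give
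$$-\tfrac{\mathrm d}{\mathrm dt}f(1/t)\ge B_j'\bigl(n+1-\min(t,T)\bigr)\ge B_j'(z-v).$$
Since $1/y\ge1/\beta+h$, we obtain
$$f(\beta)-f(y)\ge\int_0^hB_j'(z-v)\,\mathrm dv\ge hB_{j-1}(z-1)\ge hV(\beta)\ge V(\beta)-V(\alpha).$$
The last step uses $\alpha=(1-h)\beta$ and concavity. By (5), $R\ge f(y)$.

Now fix $d\ge d_0$ and let $\beta$ range over $[0,(1+d)y_0]$. On this interval $f(\beta/(1+d))$ is linear in $\beta$, and (ii) holds at both endpoints. Moreover, $R$ is concave in $\beta$ on each of $[0,d]$ and $[d,\infty)$. So it suffices to check the point $\beta=d$ when it lies inside the interval. That is, we must show
$$U(d)\ge f'(0)\frac d{1+d}\qquad\text{for } d_0\le d<d_1:=\frac{y_0}{1-y_0}.$$
If $d\le y_0$, this follows from (6), because $p\le d/(1+d)$.

Suppose that $d>y_0$. By (6), $U(y_0)\ge(1-p)f(y_0)$. The first case, with both $\beta$ and $d$ equal to $d_1$, gives $U(d_1)\ge f(y_0)$. Since $d_0\le d_1\le1$, we also have $p\le d_1/(1+d_1)^2=y_0(1-y_0)$. Concavity of $U$ on $[y_0,d_1]$ now yields
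$$\frac{U(d)}{f'(0)}\ge y_0-\frac{p(1-y_0)}{y_0}(d_1-d)\ge\frac{d_1}{1+d_1}-\frac{d_1-d}{(1+d_1)^2}\ge\frac d{1+d}.\qquad∎$$

### 2.3 Proof of Theorem 3

Keep $k$ and $T$ fixed, and use induction on $\sum_i(k_i+1)$. An empty family has cost $1$, so assume that all the families are nonempty. Then $s\ge2$. If some $k_i=0$, then $\mathcal F_i=\{\emptyset\}$, and we delete it and apply induction. So assume that all $k_i\ge1$.

Let $x$ have maximum degree in $\mathcal F_1$. On the ground set $[n]\setminus\{x\}$ consider
$$\mathcal F_i(x)=\{F\setminus\{x\}:x\in F\in\mathcal F_i\},\qquad\mathcal F_i(\bar x)=\{F\in\mathcal F_i:x\notin F\}.$$
Let their costs be $\alpha_i$ and $\beta_i$ respectively, and put $d=\sum_i\beta_i-1$.

For each $i$, the family $\mathcal F_i(x)$ and the families $\mathcal F_l(\bar x)$, $l\ne i$, are cross-dependent and satisfy (4). By induction, $\alpha_i\ge\beta_i-d$. Hence
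$$\binom n{k_i}-|\mathcal F_i|\ge f_{n-1,k_i}(\beta_i)+f_{n-1,k_i-1}\bigl((\beta_i-d)_+\bigr). \tag{8}$$

We check that $d\ge0$. For $y\le1$ and $j=k_1$,
$$f_{n-1,j}(y)\Big/\binom{n-1}j\le f_{n-1,j-1}(y)\Big/\binom{n-1}{j-1},$$
because $B_j/B_{j-1}$ is increasing and $\pi_{n-1,j}\ge\pi_{n-1,j-1}$. By the choice of $x$, the density of $\mathcal F_1(x)$ is at least that of $\mathcal F_1(\bar x)$. Thus $\alpha_1\le\beta_1$, and so $d\ge0$.

Put $p_i=\frac{k_i+1}{n+1}$ and $P=\max p_i$. By (4),
$$\sum_ip_i+(T+3)P\le1.$$
In particular $P\le\frac1{T+4}\le\frac{T+1}{(T+2)^2}$. So there is $d_0\in(0,\frac1{T+1}]$ with $d_0/(1+d_0)^2=P$.

If $d\ge d_0$, then (8) and Lemma 4(ii) show that $\mathcal F_i$ has cost at least $\beta_i/(1+d)$. These numbers sum to $1$.

If $d\le d_0$, then
$$Td(1+d)\le TP(1+d_0)^3\le(T+3)P,$$
since $(T+3)(T+1)^3-T(T+2)^3=2T+3>0$. By (8) and Lemma 4(i), the costs sum to at least
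$$1+d-d\Bigl(\sum_ip_i+Td(1+d)\Bigr)\ge1.\qquad∎$$

## 3. A tail inequality with a stability term

Let $(\xi_0,\dots,\xi_k)$ be uniformly distributed on the simplex $\{\xi_i\ge0,\ \sum\xi_i=1\}$. We use the following result.

**Theorem (Vlassis–Thomas [VT]; restated in [NW, §2]).** *Let $K(y)=\Pr(\sum_{i=1}^ky_i\xi_i\le1)$. If $Y_1,\dots,Y_k$ are independent and nonnegative with $\mathbb EY_i\le1$, then $\Pr(K(Y)\le a)\le a$ for all $a\in[0,1]$.*

Without its stability term, the next lemma is due to Fu et al. [Fu]; see also [NW]. The equality case was determined in [CLZ]. We refine their geometric approach to obtain a gain that is uniform in $k$.

**Lemma 5.** *Let $0<\eta\le1$. Let $X,X_1,\dots,X_k$ be i.i.d. with values in $[0,1]$ and $\mathbb EX\le\frac{1-\eta}{k+1}$. Then*
$$\Pr\Bigl(\sum_iX_i<1\Bigr)\ge\Bigl(1-\mathbb EX+\frac\eta{20}\,\mathbb E[X(1-X)]\Bigr)^k .$$

**Proof.** Put $\kappa=\eta/20$, $\varphi(x)=x-\kappa x(1-x)$ and $\mu=\mathbb E\varphi(X)$. We may assume $\mu>0$. Apply the Vlassis–Thomas theorem to $Y_i=\varphi(X_i)/\mu$ with $a=1-(1-\mu)^k$. It then suffices to prove that, for all $x\in[0,1]^k$ with $\sum x_i\ge1$,
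$$\Pr(S>\mu)\ge(1-\mu)^k,\qquad\text{where }S=\sum_{i=1}^k\varphi(x_i)\xi_i. \tag{9}$$
Since $\varphi$ is increasing, we may assume $\sum x_i=1$. Put $v=1-\sum x_i^2$, so that $\sum\varphi(x_i)=1-\kappa v$.

Suppose that (9) fails. By the Brunn–Minkowski inequality, $h(z)=\Pr(S>z)^{1/k}$ is concave for $z\le\max\varphi(x_i)$, and it vanishes beyond that point. Note that $\max\varphi(x_i)\ge(1-\kappa)/k>\mu$.

We have $h(0)=1$ and $h(\mu)<1-\mu$. So a supporting line of $h$ at $\mu$ has slope $-1/(1-c)$ for some $c\in(0,1)$, and
$$h(z)\le\Bigl(1-\frac{z-c\mu}{1-c}\Bigr)_+\quad\text{for all }z.$$
Since $\Pr(\xi_1>z)=(1-z)^k$ on $[0,1]$, this says that $S$ is stochastically dominated by $S'=c\mu+(1-c)\xi_1$. Comparing means gives $1-\kappa v\le1-c\eta$. Hence $v>0$ and $c\le\kappa v/\eta$.

For positive $b_0,\dots,b_k$ we have $\mathbb E(\sum b_i\xi_i)^{-k-1}=\prod b_i^{-1}$. This follows by integrating $e^{-\sum b_it_i}$ over the positive orthant along rays. Comparing $\mathbb E(1+S)^{-k-1}$ with $\mathbb E(1+S')^{-k-1}$ therefore gives
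$$\prod_i\bigl(1+\varphi(x_i)\bigr)\le(1+c\mu)^k(2-c+c\mu)\le2e^c\le2+4\kappa v/\eta .$$
The terms of degree at most two show that the left side is at least $2-\kappa v+(1-\kappa)^2v/2$. Thus $(1-\kappa)^2/2\le\kappa+4\kappa/\eta\le1/4$, which is false. ∎

## 4. Proof of Theorem 2: approximate structure

Let $C$ be a large absolute constant. Suppose that $n\ge(k+1)(s+Cs^{6/7})$ and that $\mathcal F_1,\dots,\mathcal F_s\subset\binom{[n]}k$ are cross-dependent, with $|\mathcal F_i|>|\mathcal A|$ for all $i$.

Shifting preserves sizes and cross-dependence [F1, HLS]. So we may assume that each $\mathcal F_i$ is *shifted*: replacing elements of a member by smaller ones, keeping them distinct, gives a member.

By Theorem 1, $n<(2s+3)(k+1)$. Therefore $\varepsilon:=\frac C3s^{-1/7}\le1$, and
$$s=(C/3)^7\varepsilon^{-7},\qquad(1+\varepsilon)(k+1)s\le n\le6sk .$$
Put $\rho_i=|\mathcal A\setminus\mathcal F_i|/\binom nk$. In this section we prove
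$$\sum_i\rho_i\le10^{-5}\varepsilon s. \tag{10}$$

Set
$$\zeta=10^{-10}\varepsilon^2,\qquad L=\bigl\lceil8\varepsilon^{-2}\log(16\varepsilon^{-2}\zeta^{-1})\bigr\rceil,\qquad\ell_0=\lceil\zeta s\rceil,\qquad J=[\min(n,Ls)].$$
Since $L/\zeta^2=O(\varepsilon^{-6}\log(2/\varepsilon))$, taking $C$ large ensures that
$$L/s\le\zeta,\qquad Ls\,e^{-\zeta^2s/(2L)}<1. \tag{11}$$
We use Chernoff's bound in the following form. If $Y$ is hypergeometric or a sum of independent $[0,1]$-valued variables, and $\mathbb EY\le\lambda\le a$, then $\Pr(Y\ge a)\le e^{-(a-\lambda)^2/(2a)}$.

**Step 1: truncation.** This step follows the junta construction of [FK1]. Call a $k$-set $F$ *regular* if $F\cap[\ell_0]=\emptyset$ and $|F\cap[\ell]|\le\ell/s$ for all integers $\ell\ge Ls$.

If the second condition fails, then $|F\cap[as]|\ge a$ for some integer $a\ge L$. For uniformly random $F$ we have $\mathbb E|F\cap[as]|\le a/(1+\varepsilon)$. Hence
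$$\Pr(F\text{ is not regular})\le\frac{\ell_0k}n+\sum_{a\ge L}e^{-\varepsilon^2a/8}\le3\zeta .$$
Each $\mathcal F_i$ has density at least $1-e^{-1/12}$, so it has regular members. Let $\theta_i$ be the minimum of $\max_{x\in J}\Pr(x\in F_i)$ over all random regular members $F_i$ of $\mathcal F_i$.

**Step 2: rounding.** We claim that
$$\sum_i\theta_i>1-\zeta. \tag{12}$$
Suppose not. Choose the $F_i$ independently from optimal distributions, and let $Y_\ell=\sum_i|F_i\cap[\ell]|$. Regularity gives $Y_\ell\le\ell$ for $\ell\le\ell_0$ and for $\ell\ge Ls$.

For $\ell_0<\ell<Ls$, the summands lie in $[0,L]$, and
$$\mathbb EY_\ell\le(1-\zeta)(\ell-\ell_0)\le\ell-\zeta\max(\ell,s).$$
Thus $\Pr(Y_\ell>\ell)\le e^{-\zeta^2s/(2L)}$. By (11), some outcome has $Y_\ell\le\ell$ for all $\ell$.

List the elements of these $F_i$, with multiplicity, as $x_1\le\dots\le x_{sk}$. Then $x_r\ge r$ for every $r$. Replacing each $x_r$ by $r$ produces pairwise disjoint members of the shifted families. This contradiction proves (12).

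**Step 3: fractional covers.** We claim that, for every $i$,
$$s\theta_i\le1+142\zeta-\varepsilon\rho_i/642. \tag{13}$$
This is clear if $s\theta_i\le1/(1+\varepsilon/2)$, so assume otherwise. We pass to a fractional cover and sample from it, as in [AFHRRS].

By the minimax theorem, there is a probability vector $u$ on $J$ that gives weight at least $\theta_i$ to every regular member of $\mathcal F_i$. Let $w=\min(1,u/\theta_i)$ on $J$ and $w=0$ elsewhere. Write $w(F)=\sum_{x\in F}w(x)$. Then $w(F)\ge1$ for every regular $F\in\mathcal F_i$. Put
$$W=\sum_xw(x)\le1/\theta_i\le(1+\varepsilon/2)s,\qquad Z=\sum_xw(x)(1-w(x)).$$

Choose $x_1,\dots,x_k\in[n]$ independently and uniformly. Add random new elements to $\{x_1,\dots,x_k\}$ to obtain a uniformly random $k$-set $F$. The expected number of repetitions is at most $k^2/(2n)$. By symmetry, the expected number of repeated or added elements lying in $J$ is at most $k^2|J|/n^2\le L/s\le\zeta$. So $w(F)=\sum_rw(x_r)$ with probability at least $1-\zeta$.

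Lemma 5 applies to the variables $w(x_r)$ with $\eta=\varepsilon/4$, and gives
$$\Bigl(1-\frac{W-\varepsilon Z/80}n\Bigr)^k\le\Pr(F\notin\mathcal F_i)+4\zeta\le\Bigl(1-\frac{s-1}n\Bigr)^k+4\zeta .$$
On $[0,s]$, the derivative of $t\mapsto(1-t/n)^k$ is at most $-1/(6es)$. Hence $W-\varepsilon Z/80\ge(1-70\zeta)s$. Equivalently,
$$\omega:=\frac Ws-1+70\zeta\ge\frac{\varepsilon Z}{80s}\ge0 .$$

Let $H=\{x:w(x)\ge1/2\}$. Then $|H|\le W+2Z$ and $w([n]\setminus H)\le2Z$. Markov's inequality gives
$$\Pr(F\in\mathcal F_i,\ F\cap H=\emptyset)\le3\zeta+2Z/s .$$
The same bound holds with $[|H|]$ in place of $H$. Indeed, $\mathcal F_i$ is shifted, and the increasing bijection $[n]\setminus[|H|]\to[n]\setminus H$ moves no element up. Since $|\mathcal F_i|>|\mathcal A|$, we get
$$\rho_i\le\Pr(F\in\mathcal F_i\setminus\mathcal A)\le3\zeta+\frac{2Z+(|H|-s+1)_+}s\le3\zeta+\frac{4Z}s+\omega\le3\zeta+\frac{321\,\omega}\varepsilon .$$
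Consequently $1/(s\theta_i)\ge W/s\ge1-71\zeta+\varepsilon\rho_i/321$, which implies (13).

Summing (13) and using (12) gives $\sum_i\rho_i\le143\cdot642\,\zeta s/\varepsilon$. This proves (10).

## 5. Proof of Theorem 2: the exact step

We give most families one element of $[s-1]$ each, and apply Theorem 3 to what remains. Put
$$T=\varepsilon s/2,\qquad m=\lfloor T/16\rfloor,\qquad q=s-m,\qquad M=\binom{n-1}{k-1}.$$
As $C$ is large, we have $T\ge2$, $T+3\le\varepsilon s$ and $m-1\ge\varepsilon s/40$. Also
$$B_{k-1}(z)\ge M/8\qquad(z\ge n-2s). \tag{14}$$
This is trivial for $k=1$. For $k\ge2$, the bound $n-k\ge(k+1)s$ shows that $B_{k-1}(z)/M\ge(1-\frac2{k+1})^{k-1}\ge e^{-2}$.

**Assigning elements to families.** For $x<s$, let $\delta_{i,x}$ be the proportion of the $k$-sets with minimum $x$ that are missing from $\mathcal F_i$.

This proportion is nondecreasing in $x$. To see this, take a uniformly random set with minimum $x+1$ and a uniformly random $z\in[x+1,n]$. Decrease by one all elements of the set that are at most $z$. The result is a uniformly random set with minimum $x$, and shiftedness applies.

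By (14), $\sum_{x<s}\delta_{i,x}\le8\rho_in/k\le48s\rho_i$. Averaging over injections and using (10), we find an injection $\sigma:[s-1]\to[s]$ with
$$\sum_{x<s}\delta_{\sigma(x),x}\le48\sum_i\rho_i\le\frac{m-1}{10}.$$
At least $q$ of these terms are at most $1/10$. Keep $q$ of the corresponding families, and reassign them in the same order to the elements of $[q]$. This increases none of the terms.

For $x\in[q]$, let $a_{i,x}$ be the number of $k$-sets $F\notin\mathcal F_i$ with $F\cap[q]=\{x\}$. Then $a_{i,x}\le\delta_{i,x}M$. So there are injections $\sigma:[q]\to[s]$ with $a_{\sigma(x),x}\le M/10$ for all $x$. Among them, choose one minimizing
$$\Delta=\frac1M\sum_{x\le q}a_{\sigma(x),x}.$$
The injection found above shows that $\Delta\le m$, so $m+\Delta\le T/8$. By minimality,
$$a_{i,x}\ge a_{\sigma(x),x}\qquad\text{for all }x\in[q]\text{ and }i\notin\sigma([q]). \tag{15}$$

**Computing the costs.** On the ground set $[q+1,n]$ define
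$$\mathcal G_x=\{F\setminus\{x\}:F\in\mathcal F_{\sigma(x)},\ F\cap[q]=\{x\}\}\qquad(x\in[q]),$$
$$\mathcal H_i=\{F\in\mathcal F_i:F\cap[q]=\emptyset\}\qquad(i\notin\sigma([q])).$$
These $s$ families are cross-dependent. For them, condition (4) reads $n+1\ge(s+T+3)(k+1)$, which holds.

By (14) and concavity, $f_{n-q,k-1}(y)\ge\min(Ty,1)\,M/8$. The family $\mathcal G_x$ misses $a_{\sigma(x),x}\le M/10$ sets, so its cost is at most $8a_{\sigma(x),x}/(TM)$. The families $\mathcal G_x$ therefore have total cost at most $8\Delta/T$.

By (15) and (2), the number of sets missing from $\mathcal H_i$ is strictly less than
$$B_k(n-s+1)-\Delta M\le B_k(n-s+1-\Delta)=f_{n-q,k}\Bigl(\frac1{m+\Delta}\Bigr).$$
So each of the $m$ families $\mathcal H_i$ has cost strictly less than $1/(m+\Delta)$.

The total cost is thus strictly less than
$$\frac m{m+\Delta}+\frac{8\Delta}T\le1 .$$
This contradicts Theorem 3 and completes the proof of Theorem 2. ∎
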